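\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Focal Curves and Integer Distances in Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

An \emph{integer distance set} is a set of points whose mutual distances are all integers. Anning and Erd\H{o}s \cite{AE} proved in 1945 that an infinite one must lie on a line. Finite ones can be arbitrarily large without being collinear, and an old problem asks for the least diameter $D_d(n)$ of an integer distance set of $n$ points that affinely span $\R^d$. The book \cite[Section 5.11]{BMP} and the paper \cite{KL} survey this problem.

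In the plane, Harborth, Kemnitz and M\"oller \cite{HKM} showed that $D_2(n)\le n^{O(\log\log n)}$. Greenfeld, Iliopoulou and Peluse \cite{GIP} proved a lower bound of the same form, by showing that a large integer distance set lies almost entirely on a line or a circle. In space, the earlier lower bounds known to us are fixed powers of $n$; see \cite{KL,No,Ep}. Here we settle the three-dimensional problem up to the constant in the exponent. We prove in Theorem \ref{teomain} that, for absolute constants $c_1,c_2>0$ and all large $n$,
\[n^{c_1\log\log n}\le D_3(n)\le n^{c_2\log\log n}.\]

The key property also appears in a different subject. Arelio, Montejano and Oliveros \cite{AMO} built bodies of constant width on pairs of confocal conics, using the fact that the squared distance between a point of one conic and a point of the other is a perfect square. We take this property as the definition of a \emph{focal} pair of algebraic curves. It is the only obstruction to a determinant argument for integer distance sets, so the problem reduces to finding the curves that are focal to themselves. In the plane these are the lines and circles. In space there are exactly two more, up to M\"obius transformations: a trefoil knot on a Dupin cyclide, and a curve of degree ten.

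Several ideas are borrowed. The plan of applying the determinant method to the distances from about $\log\log N$ fixed points is due to \cite{GIP}, and we use the real-analytic form of that method from Bombieri and Pila \cite{BP}. The study of focal curves through isotropic lines is classical \cite{Da}. Trigonometric curves with rational chords, of the same kind as our trefoil, were used by Qiu \cite{Qi} to construct rational distance sets, and we claim no novelty for that example.

Section 2 introduces focal curves, and Section 3 classifies the self-focal curves of $\R^3$. In Section 4 we show that an integer distance set of diameter $N$ in $\R^3$ lies, apart from $(\log N)^{O(1)}$ points, on one such curve or on a focal pair of circles. Section 5 counts the points on these curves and proves the main theorem. In Section 6 we determine the space curves that can contain an infinite set with rational distances, and we say what remains open in higher dimensions.

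\section{Focal curves}

We write $|x-y|^2$ for the polynomial $\sum(x_i-y_i)^2$, also at complex points. Give $\C^{d+2}$ the bilinear form
\[\la(a,x,b),(a',x',b')\ra=ab'+a'b-2x\cdot x',\]
and put $\hat x=(1,x,|x|^2)$, so that $\la\hat x,\hat y\ra=|x-y|^2$. On $\R^{d+2}$ the form has signature $(1,d+1)$. Its real isotropic directions are the points of $\R^d$ and the point $\infty=(0,0,1)$, and its real isometries act on them as the M\"obius transformations. Two facts will be used often.
\begin{enumerate}[a)]
\item Orthogonal real isotropic vectors are proportional.
\item A real subspace containing two non-proportional isotropic vectors is nondegenerate, and its orthogonal complement is negative definite.
\end{enumerate}

A \emph{real curve} is an irreducible algebraic curve $C\subset\C^d$ with infinitely many real points. Let $\widetilde C$ be its smooth projective model. The map $x\mapsto\hat x$ extends to a morphism $X\colon\widetilde C\to\PP^{d+1}$, birational onto its image and of degree at most $2\deg C$. We regard $X$ as a vector of sections of a line bundle with no common zero, and we write $X_0$ for its first coordinate. The linear span $V_C$ of its values is nondegenerate by b).

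If $C'$ is another real curve, with map $Y$, put
\[B(t,s)=\la Y(t),X(s)\ra,\qquad (t,s)\in\widetilde C'\times\widetilde C.\]
This is the squared distance multiplied by $Y_0(t)X_0(s)$. The curves $\{t\}\times\widetilde C$ and $\widetilde C'\times\{s\}$ are called \emph{fibers}.

\begin{defn}
The curves $C$ and $C'$ are \emph{focal} if every component of the divisor of $B$ that is not a fiber has even multiplicity. The curve $C$ is \emph{self-focal} if it is focal to itself.
\end{defn}

Both notions are M\"obius invariant. Confocal conics are focal. For instance, the distance between the points $(2t,0,t^2-\frac12)$ and $(0,2s,\frac12-s^2)$ of two confocal parabolas is $1+t^2+s^2$; see \cite[Section 2]{AMO}. Note also that if $C=C'$, or if $V_C=V_{C'}=\C^{d+2}$, then no fiber is a component of the divisor of $B$.

We now describe three configurations in the unit sphere $\mathbb S^3\subset\R^4$. A \emph{M\"obius image} of one of them is its image under a conformal diffeomorphism $\mathbb S^3\to\R^3\cup\{\infty\}$. Lines count as circles. The first configuration is the pair of circles
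\[\mathcal H\colon\quad(\cos\theta,\sin\theta,0,0),\qquad(0,0,\cos\theta,\sin\theta).\]
One of its M\"obius images is a circle together with its axis, the confocal pair that produces the Meissner bodies in \cite{AMO}. The other two are the curves
\begin{align*}
\mathcal T\colon&\quad\tfrac1{\sqrt5}\,(2\cos2\theta,\ 2\sin2\theta,\ \cos3\theta,\ \sin3\theta),\\
\mathcal K\colon&\quad\tfrac1{p_0}\Big(p_1\cos\theta,\ p_2\sin\theta,\ \sqrt{\tfrac32}\,\sin2\theta,\ \tfrac1{\sqrt8}\sin4\theta\Big),
\end{align*}
where
\[p_0=1+\cos^2\theta\sin^2\theta,\quad p_1=\sin^4\theta-3\sin^2\theta+1,\quad p_2=\cos^4\theta-3\cos^2\theta+1.\]
The trefoil $\mathcal T$ lies on a torus whose M\"obius images are Dupin cyclides.

For two parameters $\theta,\varphi$ put $u=\cos\theta\cos\varphi$ and $v=\sin\theta\sin\varphi$. Direct expansion gives
\begin{equation}\label{eqT}
(1-u-v)(3+2u+2v)^2=5-4\cos2(\theta-\varphi)-\cos3(\theta-\varphi)
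\end{equation}
and, after sorting the monomials by the parities of their exponents,
\begin{multline}\label{eqK}
(1-u-v)(1+u+v+u^2+v^2-uv)^2\\
=p_0(\theta)p_0(\varphi)-u\,p_1(\theta)p_1(\varphi)-v\,p_2(\theta)p_2(\varphi)-4uv(1+u^2+v^2).
\end{multline}
Since $4uv=\sin2\theta\sin2\varphi$ and $1+u^2+v^2=\frac32+\frac12\cos2\theta\cos2\varphi$, the right-hand sides are the functions $B$ of $\mathcal T$ and $\mathcal K$.

Put $z=\tan(\theta/2)$ and $w=\tan(\varphi/2)$. Then $1-u-v=2(z-w)^2/((1+z^2)(1+w^2))$. After clearing denominators, $B$ becomes in both cases a constant times $F^2$, where
\begin{equation}\label{eqF}
F(z,w)=(z-w)\,q(z,w)
\end{equation}
has integer coefficients and $q$ has no zero on $\PP^1(\R)\times\PP^1(\R)$. For $\mathcal K$, the last assertion holds because the squared factor in \eqref{eqK} equals $\frac12((1+u)^2+(1+v)^2+(u-v)^2)$. Thus $\mathcal T$ and $\mathcal K$ are self-focal. So is a circle, for which $q=1$.

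\section{Self-Focal Curves in Space}

In this section $d=3$ and $C$ is self-focal. A point of $\widetilde C$ is \emph{generic} if it lies outside a finite set, which we enlarge as needed. Since the divisor of $B$ contains no fiber, we may assume that the zeros of $B(t,\cdot)$ are generic whenever $t$ is. Primes on $X$ denote derivatives in a local parameter. By a), $\la X',X'\ra\ne0$ at generic real points, and hence at all generic points.

\begin{lema}
There are a line bundle $L$ on $\widetilde C$, of some degree $m\ge1$, and an antisymmetric $F\in H^0(L)\otimes H^0(L)$ with $B=F^2$. The section $F$ vanishes simply along the diagonal. If $m=1$, then $C$ is a circle.
\end{lema}

\begin{proof}
Write the divisor of $B$ as $2E$. The class of the restriction of $E$ to $\{t\}\times\widetilde C$ is a square root of $X^*\mathcal O(1)$. There are finitely many such roots, so this class $L$ does not depend on $t$. By the seesaw principle and symmetry, $\mathcal O(E)=L\boxtimes L$. This gives $F$, and $F(s,t)=\pm F(t,s)$. Since $\la X',X'\ra\not\equiv0$, the section $B$ vanishes to order exactly two along the diagonal. So $F$ vanishes simply there and is antisymmetric. If $m=1$, then $X$ has degree two, so $\dim V_C=3$ and $C$ is a circle.
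\end{proof}

From now on assume that $m\ge2$.

\subsection{Null Normals}

\begin{defn}
A \emph{null normal} at $t$ is a totally isotropic plane of $V_C$ that contains $X(t)$ and is orthogonal to $X'(t)$. We view it as a line in $\PP^4$, and we say that $s\in\widetilde C$ lies on it if $X(s)$ does.
\end{defn}

\begin{lema}\label{lemnull}
We have $V_C=\C^5$, and a generic point $t$ has exactly two null normals. The zeros of $F(t,\cdot)$ are simple, and they are exactly the points on these two lines. Each of the two lines is a null normal at every point of $\widetilde C$ that lies on it.
\end{lema}

\begin{proof}
Since $m\ge2$, the section $F(t,\cdot)$ has a zero $s\ne t$. The first derivatives of $B=F^2$ vanish at $(t,s)$, so
\[\la X(t),X(s)\ra=\la X'(t),X(s)\ra=\la X(t),X'(s)\ra=0.\]
Hence $X(t)$ and $X(s)$ span a null normal at both $t$ and $s$. Conversely, every point on a null normal at $t$ is a zero of $F(t,\cdot)$.

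The null normals at $t$ correspond to the isotropic directions of
\[\Pi(t)=\big(V_C\cap\{X(t),X'(t)\}^\perp\big)/X(t),\]
which is nondegenerate of dimension $\dim V_C-3$. One such direction exists, so $\dim V_C=5$ and there are exactly two.

Suppose that the divisor of $F$ had a multiple component. For generic $t$, some isotropic vector $X(s)$ would then be orthogonal to the hyperplane spanned by $X,X',X'',X'''$ at $t$. For generic real $t$, the first three vectors span a nondegenerate real space that contains an isotropic vector, so the normal of this hyperplane is not isotropic, by b). The same then holds for all generic $t$, a contradiction. Thus the divisor of $F$ is reduced, and it meets a generic fiber transversally.
\end{proof}

\begin{lema}\label{lemrat}
We have $\widetilde C=\PP^1$, and the sections $F(t,\cdot)$ span $H^0(L)$. Each null normal $\ell$ at a generic point contains exactly $k$ points of $\widetilde C$, where $m=2k-1$ and $k\in\{2,3\}$. If $y$ is any other point of $\ell$, then $\la y,X(\cdot)\ra$ has a zero of odd order.
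\end{lema}

\begin{proof}
Let the two null normals at a generic point contain $k\ge k'$ points of $\widetilde C$. By Lemma \ref{lemnull}, $m=k+k'-1$. Let $t_1,\dots,t_k$ be the points on the first line $\ell$, and put $F_i=F(t_i,\cdot)$.

The squares $F_i^2=\la X(t_i),X(\cdot)\ra$ are pairwise non-proportional members of a pencil. On a small disc we can therefore write $F_i=c_ih\sqrt{f-e_i}$, with $c_i\neq0$, a nonconstant function $f$ and distinct constants $e_i$. As functions of $f$, the roots $\sqrt{f-e_i}$ branch at different points. Hence $F_1,\dots,F_k$ are linearly independent.

Let $W\subset H^0(L)$ be the span of all the $F(t,\cdot)$. Then $F$ is a nondegenerate alternating form on $W^*$. The evaluations at $t_1,\dots,t_k$ are independent, and they span an isotropic subspace because $F(t_i,t_j)=0$. Consequently
\[\dim W\ge2k\ge m+1.\]
On a curve of positive genus, a line bundle of degree $m\ge1$ has at most $m$ independent sections. So $\widetilde C=\PP^1$, $W=H^0(L)$ and $k=k'$.

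Now write $F_i=GQ_i$, where the binary form $G$ of degree $k$ vanishes at $t_1,\dots,t_k$. The form $Q_i$ has degree $k-1$ and no zero on $\ell$. If $s$ were a common zero of $Q_1$ and $Q_2$, then $X(s)$ would be isotropic and orthogonal to the maximal isotropic plane $\ell$, and so it would lie on $\ell$. Thus $Q_1^2/Q_2^2$ is a map $\PP^1\to\PP^1$ of degree $2k-2$, with total ramification $4k-6$. Each $Q_i^2$ defines a fiber of this map that contributes at least $k-1$ to the total. Therefore $k(k-1)\le4k-6$, which forces $k\in\{2,3\}$ and equality. So no other member of the pencil is a square, and this is the last assertion.
\end{proof}

Since $C$ is real, we may choose a real parameter $z$ on $\PP^1$ and take $X$ to consist of real binary forms. Then $B\ge0$ at real points. So $F$ is real and has the form \eqref{eqF}, with $q$ real and symmetric.

By Lemma \ref{lemrat}, the map $z\mapsto F(z,\cdot)$ is a rational normal curve, and hence an embedding. It follows that $X$ is an embedding too. Indeed, if $X(z)$ is proportional to $X(w)$, then $F(z,\cdot)$ is proportional to $F(w,\cdot)$. If $X'(z)$ is a multiple of $X(z)$, then $\partial_zF(z,\cdot)$ is a multiple of $F(z,\cdot)$. Moreover,
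\begin{equation}\label{eqspeed}
\la X'(z),X'(z)\ra=-2q(z,z)^2.
\end{equation}
By a), it follows that $q$ has no zero on $\PP^1(\R)\times\PP^1(\R)$.

Let $[\ ,\ ]$ be the form on $\C^3$ with matrix $\operatorname{diag}(1,-1,-1)$, and let $e(z)=(1,\cos\theta,\sin\theta)$, where $z=\tan(\theta/2)$. After normalization, the symmetric forms of bidegree $(2,2)$ are the expressions $[Me(z),e(w)]$ with $M$ self-adjoint. The real isometries of $[\ ,\ ]$ correspond to real projective changes of $z$. Finally, the function $B$ determines $X$ up to a real isometry, because $X$ spans $\C^5$. So it is enough to identify $B$ up to a positive factor.

\subsection{The Two Exceptional Curves}

\begin{lema}
If $k=2$, then $C$ is a M\"obius image of $\mathcal T$.
\end{lema}

\begin{proof}
Here $q=[Me(z),e(w)]$ with $M$ real. The quadratic forms $[x,x]$ and $[Mx,x]$ on $\R^3$ have no common nontrivial zero, so they can be diagonalized simultaneously \cite{Ca}. Since $q$ has no real zero, we may therefore assume that
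\[B=(1-u-v)(1+bu+cv)^2,\qquad |b|,|c|<1.\]
Sorting by parity writes $B$ as a sum of four bilinear forms on independent spaces of trigonometric polynomials:
\begin{align*}
B={}&\big(1+(b^2-2b)u^2+(c^2-2c)v^2\big)+u\big(2b-1-b^2u^2-(c^2+2bc)v^2\big)\\
&+v\big(2c-1-(b^2+2bc)u^2-c^2v^2\big)+2Puv,
\end{align*}
where $P=bc-b-c$. In the basis $\cos^2,\sin^2$, the form $\alpha+\beta u^2+\gamma v^2$ has determinant $\alpha\beta+\alpha\gamma+\beta\gamma$. Hence the first three summands, none of which is zero, have determinants
\[P(P+2),\qquad P(P+2b^2),\qquad P(P+2c^2).\]
The rank of $B$ is five. So $P\ne0$, and exactly two of these determinants vanish. As $|b|,|c|<1$, this means that $P=-2b^2=-2c^2$. If $c=-b$, then $P=-b^2$, which is impossible. Hence $b=c=2/3$, and $B$ is proportional to \eqref{eqT}.
\end{proof}

\begin{lema}
If $k=3$, then $C$ is a M\"obius image of $\mathcal K$.
\end{lema}

\begin{proof}
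Regard $\Pi(z)$ as a quadratic plane over the field $\C(z)$. Modulo squares, its discriminant is $\la X',X'\ra$, which is a square by \eqref{eqspeed}. So the two null normals $\ell_+(z)$ and $\ell_-(z)$ depend rationally on $z$. For generic real $z$ the plane $\Pi(z)$ is real and definite, so complex conjugation interchanges the maps $\ell_+$ and $\ell_-$. In particular, they have the same degree $j$ onto their images in the Grassmannian.

If the two images coincided, a generic null normal would contain $2j$ points of $\widetilde C$. Since $k=3$, the images are different. Thus the three points on a generic line $\ell_\pm(z)$ form a fiber of the map $\ell_\pm$. It follows that $q$ is proportional to $q_+q_-$, where $q_\pm=[M_\pm e(z),e(w)]$ is a symmetric form of bidegree $(2,2)$ that vanishes when $z\ne w$ and $\ell_\pm(z)=\ell_\pm(w)$. We may take $M_-=\overline{M_+}$. Since $F$ is squarefree, so are $q_+$ and $q_-$, and they are not proportional.

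Let $z_1,z_2,z_3$ be a generic fiber of $\ell_+$. The vectors $e(z_i)$ form a basis that is orthogonal for $q_+$ and isotropic for $[\ ,\ ]$, and $q_+(z_i,z_i)\ne0$. Hence $M_+$ is invertible and
\begin{equation}\label{eqtrace}
\operatorname{tr}M_+^{-1}=0.
\end{equation}
In the proof of Lemma \ref{lemrat} we now have $Q_i=[y_i,e(\cdot)]$, up to scalars, where $y_i=M_-e(z_i)$. The three squares $Q_i^2$ lie in a pencil, so $\sum c_iQ_i^2=0$ with all $c_i\ne0$. The nonzero quadratic form $\sum c_i[y_i,x]^2$ vanishes on the conic $[x,x]=0$, so it is a multiple of $[x,x]$. Therefore the basis $y_1,y_2,y_3$ is orthogonal.

We have shown that $[M_-^2e(z),e(w)]$ vanishes on the curve $q_+=0$. So $M_-^2$ is proportional to $M_+$, and likewise $M_+^2$ is proportional to $M_-$. Hence $M_+^3$ is a scalar. By \eqref{eqtrace}, there is an orthogonal basis in which, up to scalars,
\[M_+=\operatorname{diag}(1,\zeta,\zeta^2),\qquad M_-=\operatorname{diag}(1,\zeta^2,\zeta),\qquad\zeta=e^{2\pi i/3}.\]
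Conjugation permutes the three eigenlines. If it interchanged two of them, $\overline{M_+}$ would be proportional to $M_+$, which we have excluded. So all three are real. After a real change of parameter, $q$ is proportional to
\[(1-\zeta u-\zeta^2v)(1-\zeta^2u-\zeta v)=1+u+v+u^2+v^2-uv,\]
and $B$ is proportional to \eqref{eqK}.
\end{proof}

The lemmas above prove the following classification.

\begin{teo}\label{teoclass}
A real curve in $\R^3$ is self-focal if and only if it is a line, a circle, or a M\"obius image of $\mathcal T$ or $\mathcal K$.
\end{teo}

\subsection{Focal Pairs}

\begin{lema}\label{lempair}
If two distinct self-focal curves in $\R^3$ are focal, then together they form a M\"obius image of $\mathcal H$. No three distinct self-focal curves are pairwise focal.
\end{lema}

\begin{proof}
Let the curves be $C$ and $C'$, with maps $X$ and $Y$. Suppose first that $C$ is not a circle, so that $V_C=\C^5$. Then $B$ has rank at least three, and its divisor has a component that is not a fiber. At a generic point $(t,s)$ of this component, the first derivatives of $B$ vanish. So $Y(t)$ and $X(s)$ span a totally isotropic plane $\ell$ that is orthogonal to both $Y'(t)$ and $X'(s)$.

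If $C'$ is a circle, then $\ell$ must contain one of the two isotropic directions $\nu$ of $V_{C'}^\perp$. Hence $V_C\subset\nu^\perp$ for one of them, which is impossible. If $C'$ is not a circle, then $V_{C'}=\C^5$, so all zeros of $B(t,\cdot)$ have even order. This contradicts the last assertion of Lemma \ref{lemrat}.

So both curves are circles, and $B$ has bidegree $(2,2)$. If its divisor were twice an irreducible curve of bidegree $(1,1)$, then every real $t$ would have a real partner $s$ with $B(t,s)=0$, and a) would give $C=C'$. Thus the divisor consists of fibers, and the pairing between $V_C$ and $V_{C'}$ has rank one. This says that $V_{C'}^\perp\subset V_C$. Therefore $\C^5$ is the orthogonal sum of the real negative definite planes $V_C^\perp$ and $V_{C'}^\perp$ and the line $V_C\cap V_{C'}$, which is the configuration $\mathcal H$. For a third circle $C''$, the plane $V_{C''}^\perp$ would have to lie in the line $V_C\cap V_{C'}$.
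\end{proof}

\section{Covering an Integer Distance Set}

In this section the dimension $d\geq2$ is arbitrary, and all constants depend only on $d$. Let $S\subset\R^d$ be an integer distance set of diameter at most $N$, where $N$ is large.

\begin{defn}
Points $p_1,\dots,p_r\in\R^d$ are \emph{independent} on an irreducible variety $V\subset\C^d$ if no nonempty product of distinct functions among $f_j(x)=|x-p_j|^2$ is a square in $\C(V)$.
\end{defn}

Fix a large constant $A$, and let $r$ be the least positive integer with $2^{r/d}\ge Ar\log N$. Then $r=O(\log\log N)$ and $2^r=O((r\log N)^d)$.

\begin{lema}\label{lemcut}
If $r$ points of $S$ are independent on $V$, then some polynomial of degree at most $(\log N)^{d+2}$ vanishes on $S$ but not identically on $V$.
\end{lema}

\begin{proof}
Let $P=\{p_1,\dots,p_r\}$ be the set of these points, and put $J=2^r$. The $J$ functions
\[\phi_I(x)=\prod_{j\in I}|x-p_j|,\qquad I\subset\{1,\dots,r\},\]
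take integer values on $S$. For $c\in S\setminus P$, put $\rho=\operatorname{dist}(c,P)/(4\sqrt d)$, and call $\{x:\|x-c\|_\infty\le\rho/2\}$ the box of $c$. For each $j$ and $i$, a bounded number of boxes cover the points of $S$ whose nearest point in $P$ is $p_j$, at a distance in $[2^i,2^{i+1})$. Hence $O(r\log N)$ boxes cover $S\setminus P$.

Fix one box. On the complex polydisc with center $c$ and radius $\rho$ we have $|f_j-f_j(c)|\le\frac9{16}f_j(c)$. So $\phi_I$ extends holomorphically to it, with $|\phi_I|\le(2N)^r$. By Cauchy's estimates,
\[\phi_I(x)=\sum_{\alpha}c_{I\alpha}\Big(\frac{x-c}\rho\Big)^\alpha,\qquad|c_{I\alpha}|\le(2N)^r.\]
Take $J$ points $x_i\in S$ in the box, and expand $\det(\phi_I(x_i))$ by the Cauchy--Binet formula. Any $J$ distinct multi-indices have total degree at least $2\kappa J^{1+1/d}$, for a constant $\kappa>0$. Also $\sum_\alpha2^{-|\alpha|/2}\le4^d$. Therefore
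\[|\det(\phi_I(x_i))|\le(J!)^2(2N)^{rJ}\,4^{dJ}\,2^{-\kappa J^{1+1/d}}\le\Big(4^d(8N)^r2^{-\kappa2^{r/d}}\Big)^J<1\]
if $A$ is large enough. The determinant is an integer, so it is zero. Hence a nontrivial relation $\sum\lambda_I\phi_I=0$ holds at all points of $S$ in the box.

The product
\[\prod_{\varepsilon\in\{\pm1\}^r}\ \sum_I\lambda_I\prod_{j\in I}\varepsilon_j\sqrt{f_j}\]
is a polynomial in $x$ of degree at most $rJ$ that vanishes at these points. By independence, the products $\prod_{j\in I}\sqrt{f_j}$ are linearly independent over $\C(V)$. So this polynomial is not zero on $V$. Now multiply $f_1\cdots f_r$ by the polynomials of all the boxes. The result has degree $O(r^2J\log N)$, which is at most $(\log N)^{d+2}$.
\end{proof}

We will use two standard facts about an irreducible variety $V$ of degree $\delta$. It is the common zero set of polynomials of degree at most $\delta$. Also, some polynomial of degree less than $\delta$ vanishes on its singular locus but not on $V$. Both follow by projecting $V$ generically onto a hypersurface.

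\begin{lema}\label{lemcover}
The set $S$ is contained in a union of points and real curves of total degree $(\log N)^{O(1)}$.
\end{lema}

\begin{proof}
Let $V$ be irreducible, of degree $\delta$ and dimension at least two. We claim that some polynomial of degree at most $\delta+(\log N)^{d+2}$ vanishes on $S\cap V$ but not on $V$.

If $V$ differs from its complex conjugate $\overline V$, take a suitable equation of $\overline V$. If $V=\overline V$ and fewer than $r$ points of $S$ are smooth points of $V$, take a polynomial for the singular locus and one linear factor for each of these points.

In the remaining case, let $p_1,\dots,p_r\in S$ be smooth points of $V$. Suppose that a product of distinct $f_i$ that includes $f_j$ is a square in $\C(V)$. It is then a square in the regular local ring at $p_j$, where the other $f_i$ are units. So the initial form of $f_j$ at $p_j$ is the square of a linear form. But this initial form is positive definite on the real tangent space, and so it has rank $\dim V\ge2$. Hence the points are independent on $V$, and Lemma \ref{lemcut} proves the claim.

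Start with $V=\C^d$, and apply the claim and B\'ezout's inequality $d-1$ times. This covers $S$ by irreducible curves of total degree $(\log N)^{O(1)}$. If such a curve, of degree $\delta$, is not a real curve, then its real points are singular or lie on a different conjugate curve. In either case there are at most $\delta^2$ of them.
\end{proof}

\begin{lema}\label{lemind}
Let $C$ and $C'$ be real curves of degree at most $\delta$, possibly equal, that are not focal, and let $h\ge1$. Among any $O(h\delta^3)$ real points of $C'$, for a suitable implied constant, there are $p_1,\dots,p_h$ that are independent on $C$. Moreover, there are distinct $s_1,\dots,s_h\in\widetilde C$ such that $f_j$ has odd order at $s_j$.
\end{lema}

\begin{proof}
Let $E$ be the divisor of $B$ with its fibers removed. Let $\Gamma\ne0$ be the reduced sum of the components of $E$ of odd multiplicity. Both divisors have degree at most $2\delta$ over each factor, and the genus $g$ of $\widetilde C$ is at most $\delta^2$.

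The derivative in the direction of $\widetilde C$ of a local equation of $\Gamma$ defines a section of $\mathcal O(\Gamma)\otimes K_{\widetilde C}$ on $\Gamma$. It does not vanish identically on any component. By the Hodge index theorem $\Gamma^2\le8\delta^2$, so this section has at most $8\delta^2+4g\delta$ zeros. Thus, for all but $O(\delta^3)$ values of $t$, the fiber $\{t\}\times\widetilde C$ is transversal to $\Gamma$ and is not a component of the divisor of $B$. Call these values good.

We choose good parameters $t_1,\dots,t_h$ of given points $p_1,\dots,p_h$ one at a time. Let $Z_j\subset\widetilde C$ consist of the zeros of $X_0$, the points $s$ with $B(\cdot,s)\equiv0$, and the zeros of $B(t_i,\cdot)$ for $i<j$. It has $O(h\delta)$ elements. Choose $t_j$ so that $\{t_j\}\times Z_j$ misses $E$. This excludes only $O(h\delta^2)$ values.

Now take $s_j$ with $(t_j,s_j)\in\Gamma$. At $s_j$ the function $f_j$ has odd order, and $f_1,\dots,f_{j-1}$ have order zero. So a product of distinct $f_i$ whose largest index is $j$ has odd order at $s_j$, and it is not a square.
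\end{proof}

\begin{teo}\label{teocover}
All but $(\log N)^{O(1)}$ points of $S$ lie on a family of self-focal curves, of total degree $(\log N)^{O(1)}$, any two of which are focal.
\end{teo}

\begin{proof}
Take the curves of Lemma \ref{lemcover}, and let $\delta$ be their total degree. Discard those that contain at most $\delta^3(\log N)^{d+2}$ points of $S$. Suppose that two remaining curves $C$ and $C'$, possibly equal, are not focal. By Lemma \ref{lemind}, some $r$ points of $S\cap C'$ are independent on $C$. Lemma \ref{lemcut} and B\'ezout's inequality then give $|S\cap C|\le\delta(\log N)^{d+2}$, a contradiction.
\end{proof}

Together with Theorem \ref{teoclass} and Lemma \ref{lempair}, this gives the structure of integer distance sets in space.

\begin{teo}\label{teostructure}
Let $S\subset\R^3$ be an integer distance set of diameter at most $N$, with $N$ large. Then all but $(\log N)^{O(1)}$ points of $S$ lie on a single M\"obius image of $\mathcal H$, $\mathcal T$ or $\mathcal K$.
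\end{teo}

\section{The Minimum Diameter}

\subsection{Integer Points on a Rational Curve}

The next lemma is a uniform version of the classical divisor argument for integer points on a conic.

\begin{lema}\label{lemint}
Let $R=(R_1,\dots,R_h)$ be a tuple of at most four rational functions of degree at most ten that generate $\C(z)$. Suppose that $R_1$ has at least two distinct poles on $\PP^1$. Then, for large $H$, at most $H^{O(1/\log\log H)}$ values of $z$ satisfy $R(z)\in\Z^h\cap[-H,H]^h$. The implied constant is absolute.
\end{lema}

\begin{proof}
The map $R$ is birational onto a curve of degree at most $40$. Apart from $O(1)$ exceptions, which we ignore, each $z$ is the only preimage of $R(z)$. We may assume that there are $M=40^2+1$ distinct integer points $a_1,\dots,a_M$ of the required kind. Change the parameter so that $0$ and $\infty$ are poles of $R_1$ and $R(1)=a_1$.

We first bound the coefficients of $R$. Consider all tuples $\widetilde R$ and numbers $z_1=1,z_2,\dots,z_M$ with the following properties.
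\begin{enumerate}[1)]
\item The numerator and the monic denominator of $\widetilde R_i$ are coprime and have the same degrees as those of $R_i$.
\item The points $0$ and $\infty$ are poles of $\widetilde R_1$.
\item $\widetilde R(z_j)=a_j$ for every $j$.
\end{enumerate}
By B\'ezout's inequality, $\widetilde R$ and $R$ parametrize the same curve. So $\widetilde R=R\circ\mu$ for a rational map $\mu$, which has degree one by 1). This map fixes $1$ and sends $0$ and $\infty$ to poles of $R_1$. Hence there are finitely many solutions.

With one extra unknown to invert the resultants and leading coefficients, 1)--3) form a polynomial system of bounded size and degree, with integer coefficients of size $O(H)$. Apply Chevalley's elimination theorem to the system with indeterminate $a_j$. It shows that the set of values of any one unknown is a Boolean combination of the zero sets of polynomials from a fixed finite list, specialized at the $a_j$. This set is finite, so each value is a root of a nonzero integer polynomial of bounded degree with coefficients of size $H^{O(1)}$.

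Therefore $R$ is defined over a number field $K$ of bounded degree. Moreover $R_1=U/V$, where $U,V\in\mathcal O_K[z]$ are coprime over $K$ and all conjugates of their coefficients have size $H^{O(1)}$. Since $0$ and $\infty$ are poles, we have $\deg U>\deg V$ and $V(0)=0$. Let $\alpha$ be the leading coefficient of $U$, and put $\beta=U(0)\ne0$.

Suppose that $R(z)=a$ is an integer point of size at most $H$. Then $z\in K$, because $z$ is the only preimage of $a$. If $b$ is the first coordinate of $a$, then $z$ is a root of $U-bV$, which has leading coefficient $\alpha$ and constant term $\beta$. So $\xi=\alpha z$ and $\beta/z$ are algebraic integers, and the ideal $(\xi)$ divides $(\alpha\beta)$. By the divisor bound, there are $H^{O(1/\log\log H)}$ such ideals.

All conjugates of $\xi$ have size $H^{O(1)}$, and hence also size at least $H^{-O(1)}$. So two values of $\xi$ that generate the same ideal differ by a unit whose logarithmic embedding lies in a cube of side $O(\log H)$. A cube of side one contains $O(1)$ units, because there are only finitely many algebraic integers of bounded degree with bounded conjugates. Thus each ideal accounts for $(\log H)^{O(1)}$ values of $z$.
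\end{proof}

\subsection{The Main Theorem}

\begin{teo}\label{teomain}
There are absolute constants $c,c'>0$ such that, for all large $N$, the following hold.
\begin{enumerate}[a)]
\item Every non-collinear integer distance set in $\R^3$ of diameter at most $N$ has at most $N^{c/\log\log N}$ points.
\item Some non-coplanar integer distance set in $\R^3$ of diameter at most $N$ has at least $N^{c'/\log\log N}$ points.
\end{enumerate}
Consequently $D_3(n)=n^{\Theta(\log\log n)}$.
\end{teo}

\begin{proof}
a) Let $S$ be such a set. By Theorem \ref{teostructure}, it suffices to bound $|S\cap C|$ when $C$ is one of the curves of Theorem \ref{teoclass}. We may assume that $|S\cap C|>10$.

Suppose that $C$ is a line. Choose a point $p\in S$ off $C$, at distance $\eta>0$ from it. Let $t$ be the arclength coordinate on $C$, with origin at a point of $S$, and let $t_0$ be the coordinate of the foot of $p$. Both $t$ and $|x-p|$ take integer values of size at most $N$ on $S\cap C$. They are parametrized by
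\[R(z)=\Big(t_0+\frac\eta2\Big(z-\frac1z\Big),\ \frac\eta2\Big(z+\frac1z\Big)\Big),\]
so Lemma \ref{lemint} applies with $H=N$.

Suppose now that $C$ is not a line. Its map $X$ consists of real binary forms of degree $2$, $6$ or $10$. If $X_0=\la X,\infty\ra$ has a real zero $z_0$, then $X(z_0)$ is the point $\infty$, and $X_0$ is proportional to $F(z_0,\cdot)^2$. In that case \eqref{eqF} shows that $z_0$ is the only real zero and has order two. Since $C$ is not a line, it follows that $X_0$ always has a non-real zero $z_1$.

Choose $p_1\in S\cap C$ with $\la\hat p_1,X(z_1)\ra\ne0$, which excludes at most ten points. Complete it to an affine basis $p_1,\dots,p_h\in S\cap C$ of the affine hull of $C$, and put
\[R_i=|x-p_i|^2=\la\hat p_i,X\ra/X_0.\]
The differences $R_i-R_1$ are affine coordinates on that hull, so the $R_i$ generate $\C(z)$. The function $R_1$ has poles at $z_1$ and $\bar z_1$. Lemma \ref{lemint}, with $H=N^2$, completes the proof of a).

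b) We use the familiar construction with many points on a line. Let $\eta$ be the product of the first $j$ odd primes. Each divisor $a\le\eta$ of $\eta^2$ gives an integer $t=(\eta^2/a-a)/2$ for which $t^2+\eta^2$ is a square. Take these $(3^j+1)/2$ points $(t,0,0)$. Add two points of the circle $x_1=0$, $x_2^2+x_3^2=\eta^2$ at distance $1$ from each other. This is a non-coplanar integer distance set of diameter at most $\eta^2$. Since $\log\eta=O(j\log j)$, we may take $j$ of order $\log N/\log\log N$.

The estimate for $D_3(n)$ follows by inverting these bounds and passing to non-coplanar subsets.
\end{proof}

\section{Rational Distances and Higher Dimensions}

Solymosi and de Zeeuw \cite{SZ} proved, using Faltings' theorem, that lines and circles are the only irreducible plane curves that contain an infinite set with rational distances. With Theorem \ref{teoclass}, their method gives the answer in space.

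\begin{teo}
An irreducible algebraic curve in $\R^3$ that contains an infinite set with rational distances is a line, a circle, or a M\"obius image of $\mathcal T$ or $\mathcal K$. Both $\mathcal T$ and $\mathcal K$ have M\"obius images that contain such a set.
\end{teo}

\begin{proof}
Let $S$ be such a set on a curve $C$ that is not self-focal. Lemma \ref{lemind} gives five points $p_j\in S$ that are independent on $C$. Adjoining the five functions $|x-p_j|$ to $\C(C)$ defines a Galois cover of $\widetilde C$ of degree $32$ with at least five branch points. By the Riemann--Hurwitz formula, its genus is at least two.

These five functions, together with the squared distances to an affine basis of $S$, map the cover birationally onto an affine curve. That curve has infinitely many rational points, so it is defined over $\mathbb Q$. This contradicts Faltings' theorem that a curve of genus at least two over $\mathbb Q$ has finitely many rational points \cite{Fa}.

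For the last assertion, project $\mathcal T$ or $\mathcal K$ stereographically from its point with parameter $0$. After scaling, the distance between the points with parameters $z$ and $w$ is
\[\frac{|F(z,w)|}{|F(z,0)F(w,0)|},\]
with $F$ as in \eqref{eqF}. This is rational for all nonzero rational $z$ and $w$.
\end{proof}

Theorem \ref{teocover} holds in every dimension, and it reduces the study of $D_d(n)$ to self-focal curves in $\R^d$. For $d\ge4$, however, a point of a curve may have infinitely many null normals, and the count in Lemma \ref{lemrat} no longer applies. We do not know whether all self-focal curves are then rational, and we do not determine the order of $D_d(n)$ for $d\ge4$. We also do not know whether a M\"obius image of $\mathcal T$ or $\mathcal K$ can carry more than $(\log N)^{O(1)}$ points of an integer distance set of diameter $N$.

\begin{thebibliography}{99}

\bibitem{AE} N. H. Anning and P. Erd\H{o}s, \emph{Integral distances}, Bull. Amer. Math. Soc. 51 (1945), 598--600.

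\bibitem{AMO} I. Arelio, L. Montejano and D. Oliveros, \emph{Peabodies of constant width}, Beitr. Algebra Geom. 64 (2023), 367--385; arXiv:2107.05769.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.

\bibitem{BMP} P. Brass, W. Moser and J. Pach, \emph{Research Problems in Discrete Geometry}, Springer, 2005.

\bibitem{Ca} E. Calabi, \emph{Linear systems of real quadratic forms}, Proc. Amer. Math. Soc. 15 (1964), 844--846.

\bibitem{Da} G. Darboux, \emph{Sur une classe remarquable de courbes et de surfaces alg\'ebriques}, Gauthier-Villars, 1873.

\bibitem{Ep} D. Eppstein, \emph{Tangent spheres and integer distances}, preprint, 2026.

\bibitem{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

\bibitem{GIP} R. Greenfeld, M. Iliopoulou and S. Peluse, \emph{On integer distance sets}, arXiv:2401.10821.

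\bibitem{HKM} H. Harborth, A. Kemnitz and M. M\"oller, \emph{An upper bound for the minimum diameter of integral point sets}, Discrete Comput. Geom. 9 (1993), 427--432.

\bibitem{KL} S. Kurz and R. Laue, \emph{Bounds for the minimum diameter of integral point sets}, Australas. J. Combin. 39 (2007), 233--240.

\bibitem{No} H. Nozaki, \emph{Lower bounds for the minimum diameter of integral point sets}, Australas. J. Combin. 56 (2013), 139--143.

\bibitem{Qi} J. Qiu, \emph{Infinite rational distance sets in affine general position: constructions in every dimension}, preprint, 2026.

\bibitem{SZ} J. Solymosi and F. de Zeeuw, \emph{On a question of Erd\H{o}s and Ulam}, Discrete Comput. Geom. 43 (2010), 393--401.

\end{thebibliography}

\end{document}
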